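\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title{Isoperimetric regions of large volume in non-compact symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{0.92\textwidth}
\noindent{\sc abstract}. We find the sharp form of the isoperimetric inequality for large volumes in every symmetric space of non-compact type and rank at least two. The isoperimetric profile is $hv+(2\lambda/h+o(1))\,v/(\log v)^2$, where $h$ is the Cheeger constant and $\lambda$ is the first Dirichlet eigenvalue of a cross-section of the Weyl chamber. We also prove a limit law for large isoperimetric regions: seen from $v^{o(1)}$ centres, their volume spreads over the whole chamber, with density the square of the first eigenfunction. No symmetry of the competitors is assumed.
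\end{minipage}

\bigskip
{\bf AMS subject classification:} 49Q10, 53A10, 53C35, 53C42.
\end{center}

\section{Introduction}\label{s:in}

On a \emph{non-compact} manifold the isoperimetric problem has two parts: to decide whether minimizers exist, and to describe them. Mondino and Nardulli \cite{MN} settled the first part for manifolds which are locally asymptotic to a space form and have Ricci curvature at least that of the space form. They closed their paper with the second part, asking for a description of the isoperimetric regions, above all those of large volume, in some non-compact Einstein manifolds. For the basic classes of such manifolds the following is known.
\begin{enumerate}
\item In non-flat \emph{ALE gravitational instantons}, and in more general asymptotically conical manifolds, large isoperimetric regions are unique and close to centred balls (Chodosh, Eichmair and Volkmann \cite{CEV}).
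\item In non-compact symmetric spaces of \emph{rank one}, the isoperimetric regions are the geodesic balls. This was the Gromov--Ros conjecture, proved recently by Kalaj \cite{Ka}.
\item In a \emph{product of two real hyperbolic spaces}, reflections reduce the problem to an ordinary differential equation (Hsiang and Hsiang \cite{HH}).
\item In a general symmetric space of non-compact type, the \emph{Cheeger constant} $h=\inf_v I(v)/v$ is known (Peyerimhoff and Samiou \cite{PS}, Wang \cite{Wa}). Here $I$ is the isoperimetric profile.
\end{enumerate}
For irreducible spaces of \emph{higher rank}, such as $SL(n,\R)/SO(n)$ with $n\ge3$, we know of no sharp result for large volumes beyond the last item. Isoperimetric regions exist, since the space is homogeneous. However, geodesic spheres do not have constant mean curvature, so there is no evident candidate. There are also no reflections, and the classical symmetrizations do not apply (see \cite{Jo}).

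Our aim is to treat large volumes in all these spaces. Let $X=G/K$ have rank $r\geq2$, let $\fa^+\subset\fa$ be a Weyl chamber, and let $2\rho$ be the sum of the positive roots with multiplicities. Then $h=|2\rho|$. We call
$$
\Delta:=\{H\in\overline{\fa^+}:\ 2\rho(H)=1\}
$$
the \emph{Weyl simplex} of $X$. It is a flat simplex of dimension $r-1$. Let $\lambda$ be its first Dirichlet eigenvalue and $\varphi>0$ the corresponding eigenfunction, with $\int_\Delta\varphi^2=1$.

\begin{thm}\label{thm:main}
Let $X$ be a symmetric space of non-compact type and rank $r\ge2$. Then, as $v\to\infty$,
\begin{equation}\label{eq:main}
I_X(v)=h\,v+\frac{2\lambda}{h}\,\frac{v}{(\log v)^2}+O\Big(\frac{v}{(\log v)^{5/2}}\Big).
\end{equation}
Moreover the boundary of every isoperimetric region of volume $v$ has mean curvature
$h+\frac{2\lambda}{h}(\log v)^{-2}+O\big((\log v)^{-5/2}\big)$.
\end{thm}

The upper bound in \eqref{eq:main} is attained by $K$-invariant sets. The main point is the lower bound, which says that no set, however asymmetric, does better to this order.

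\begin{rem}
In rank one, $I_X(v)-hv=O(v^\theta)$ for some $\theta<1$. In higher rank, Laplace's method shows that a geodesic ball of volume $v$ has perimeter $hv+\big(\frac{(r-1)h}{2}+o(1)\big)v/\log v$. Its excess over $hv$ is therefore too large by a factor of order $\log v$.
\end{rem}

The next theorem describes what replaces the ball. Let $\kappa(p,q)\in\overline{\fa^+}$ be the vector-valued distance between $p,q\in X$ (see Section \ref{Sec:NP}).

\begin{thm}\label{thm:shape}
Let $X$ be as in Theorem \ref{thm:main}. Let $\Omega_j\subset X$ be isoperimetric regions of volumes $v_j\to\infty$, or more generally sets of volumes $v_j\to\infty$ with $\P(\Omega_j)\le I_X(v_j)+o\big(v_j/(\log v_j)^2\big)$. Then there are Borel maps $c_j:\Omega_j\to X$, taking at most $v_j^{o(1)}$ values, such that
$$
\lim_{j\to\infty}\frac1{v_j}\int_{\Omega_j}\psi\Big(\frac{\kappa(p,c_j(p))}{\log v_j}\Big)\,dV(p)=\int_\Delta\psi\,\varphi^2
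$$
for every bounded continuous function $\psi$ on $\fa$.
\end{thm}

Thus most of the volume lies near spheres of the polyhedral Finsler metric $2\rho\circ\kappa$ (see \cite{KL}), and it is spread over the whole Weyl simplex. For a geodesic ball seen from its centre, the limit would be a Dirac mass. The number of centres is optimal in the class of sets considered, since a disjoint union of $v_j^{o(1)}$ congruent isoperimetric regions belongs to it. For exact minimizers we expect one centre and $K$-invariance. We do not prove this, nor do we address the Eguchi--Hanson problem of \cite{MN}.

To prove the lower bound we foliate $X$ by the flats asymptotic to a fixed chamber. We show that a set of volume $v$ and perimeter $O(v)$, after a negligible part is removed, meets each flat in distant clusters, each lying in a simplex of size $\log v+O(\log\log v)$. The reason is that a wider cluster makes the set nearly invariant under long translations along the simple root groups, and products of these translations would fill a volume larger than $v$. On each cluster the excess of perimeter is essentially a Dirichlet integral, and this produces $\lambda$.

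Several ideas come from elsewhere. The pruning and iterated products in Section \ref{Sec:General} are a form of Christ's method of refinements \cite{Ch}. Erschler \cite{Er} used a related pruning for wreath products. Logarithmic terms are familiar from the isoperimetry of groups of exponential growth \cite{CS,Pi}, where they are usually determined up to constants. The competition between a Dirichlet eigenvalue and an entropy goes back to Donsker and Varadhan \cite{DV}.

Section \ref{Sec:NP} fixes the notation. Section \ref{Sec:General} contains the inequality on a flat and the confinement to simplices. The two theorems are proved in Section \ref{Sec:Proofs}, and Section \ref{Sec:Examples} gives explicit constants and open problems.

\section{Notation and preliminaries}\label{Sec:NP}

We write $V(\Omega)$ for the volume of $\Omega\subset X$, $\P(\Omega)$ for its perimeter, and $\P(\Omega;W)$ for its perimeter in a Borel set $W$. The \emph{isoperimetric profile} is $I_X(v):=\inf\{\P(\Omega):V(\Omega)=v\}$. The letters $C,c$ denote positive constants which depend only on $X$ and may change from line to line.

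Since $X$ is homogeneous, isoperimetric regions exist for every volume and are bounded (see \cite{Mo} and \cite[Sections 1 and 2]{MN}). Each has a \emph{mean curvature} $\mathsf H\in\R$, characterized by $\delta\P=\mathsf H\,\delta V$ along all smooth flows. Every set of finite volume and perimeter can be approximated, in $L^1$ and in perimeter, by bounded open sets with smooth boundary.

We use the standard structure theory \cite{He,Kn}. Let $G=KAN$ be an Iwasawa decomposition, $o$ the point fixed by $K$, and $\fn=\bigoplus_{\alpha>0}\fg_\alpha$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots; they form a basis of $\fa^*$. The metric of $X$ induces an inner product on $\fa\oplus\fn$ for which $\fa$ and the $\fg_\alpha$ are mutually orthogonal. Let $\xi\in\fa$ be the unit vector dual to $2\rho/h$. We shall need two facts:
\begin{enumerate}[(a)]
\item $\alpha_i(\xi)>0$ for all $i$, and $2\rho$ is a combination of the $\alpha_i$ with positive integer coefficients;
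\item the spaces $\fg_{\alpha_1},\dots,\fg_{\alpha_r}$ generate the Lie algebra $\fn$ (see \cite[Sections 3.1--3.2]{CaS}).
\end{enumerate}

We identify $N\times\fa$ with $X$ by $(n,H)\mapsto ne^{-H}o$. An orthonormal frame consists of the constant fields of an orthonormal basis of $\fa$ and of the fields $e^{-\alpha(H)}Y$, where $Y$ runs over an orthonormal basis of each $\fg_\alpha$ and is viewed as a left-invariant field on $N$. Hence
$$
dV=dn\,d\mu(H),\qquad d\mu:=e^{2\rho(H)}dH,
$$
where $dn$ is a Haar measure on $N$. We write $|E|$ for the Haar measure of $E\subset N$. For $m\in\fa$ we have $|e^{-m}Ee^m|=e^{-2\rho(m)}|E|$.

The sets $\{n\}\times\fa$ are flats. For a bounded open set $\Omega$ with smooth boundary put $\Omega_n:=\{H:(n,H)\in\Omega\}$. By the coarea formula, for every Borel set $W\subset\fa$,
\begin{equation}\label{eq:slice}
\int_N\Big(\int_W e^{2\rho}\,d|D\one_{\Omega_n}|\Big)dn\le \P(\Omega;N\times W).
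\end{equation}

The \emph{vector-valued distance} $\kappa(p,q)$ is the unique $H\in\overline{\fa^+}$ such that $(p,q)=(go,ge^Ho)$ for some $g\in G$. It is $1$-Lipschitz in each variable, and
\begin{equation}\label{eq:kappa}
\kappa(ne^{-H}o,ne^{-m}o)=H-m\qquad\text{whenever }H-m\in\overline{\fa^+}.
\end{equation}

Put $\fa':=\ker\rho$ and write $H=y+t\xi$ with $y=\pi(H)\in\fa'$, so that $2\rho(H)=ht$. The simplex $\Delta':=\pi(\Delta)=\Delta-\xi/h$ has $0$ as an interior point, and we regard $\varphi$ also as a function on $\Delta'$. The \emph{solid simplex} with apex $m$ and size $s$ is
$$
S(m,s):=\{H:\ H-m\in\overline{\fa^+},\ 2\rho(H-m)\le s\}.
$$
Its diameter is $\gamma s$ for a constant $\gamma>0$. By (a),
\begin{equation}\label{eq:proj}
\pi(S(m,s))=\pi(m)+s\Delta'.
\end{equation}
Finally, let $\Lambda:=\{H:\alpha_i(H)\in\Z\text{ for all }i\}$ and $Q:=\{H:0\le\alpha_i(H)<1\text{ for all }i\}$. The \emph{cells} $H+Q$, $H\in\Lambda$, partition $\fa$.

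\begin{lem}\label{lem:prod}
Let $d=\dim N$. There are unit vectors $Y_k\in\fg_{\alpha_{i(k)}}$, $1\le k\le d$, and constants $c,q>0$ such that the map
$$
\Phi(t_1,\dots,t_d):=\exp(t_1Y_1)\cdots\exp(t_dY_d)
$$
satisfies $|\Phi(S)|\ge c\,\mathcal L^d(S)^{q}$ for every Borel set $S\subset[-1,1]^d$.
\end{lem}

\begin{proof}
Let $k$ be the largest integer for which some such product with $k$ factors has rank $k$ at some point. Near that point its image is a $k$-dimensional submanifold of $N$. Every left-invariant field $Y\in\fg_{\alpha_i}$ is tangent to this submanifold, since otherwise a further factor $\exp(tY)$ would raise the rank. So all brackets of such fields are tangent too, and $k=d$ by (b).

In exponential coordinates $\Phi$ is polynomial, and its Jacobian $J$ is a non-zero polynomial. Hence $\mathcal L^d(\{t\in[-1,1]^d:|J(t)|\le\eta\})\le C\eta^{a}$ for some $a>0$ and all $\eta>0$ (see \cite{CW}). Choosing $\eta$ so that the right side equals $\mathcal L^d(S)/2$ gives $\int_S|J|\ge c\,\mathcal L^d(S)^{1+1/a}$. By B\'ezout's theorem, each point of $N$ has at most $C$ preimages at which $J\ne0$. The area formula concludes the proof.
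\end{proof}

We fix these vectors, and put $B:=\Phi([-1,1]^d)$ and $B_m:=e^{-m}Be^m$.

\section{Some general properties of sets whose perimeter is comparable to their volume}\label{Sec:General}

\subsection{An inequality on a flat}

For a non-negative $U\in L^1(\fa')$ set
$$
\cF(U):=\sup\Big\{\int_{\fa'}U\,(h\zeta_0+\diver\zeta)\,dy:\ (\zeta_0,\zeta)\in C^1_c(\fa';\R\times\fa'),\ \zeta_0^2+|\zeta|^2\le1\Big\}.
$$
This functional is convex, $1$-homogeneous and translation invariant. It equals $\int\sqrt{h^2U^2+|\nabla U|^2}$ when $U\in W^{1,1}$. Since $e^{ht}(h\zeta_0+\diver\zeta)$ is the divergence in $\fa$ of $e^{ht}(\zeta_0\xi+\zeta)$, every non-negative $f\in BV(\fa)$ with compact support satisfies
\begin{equation}\label{eq:fibre}
\cF(U)\le\int_\fa e^{2\rho}\,d|Df|,\qquad\text{where } U(y):=\int_\R f(y+t\xi)\,e^{ht}dt .
\end{equation}

\begin{lem}\label{lem:flat}
Let $s$ be large, and let $U\ge0$ be supported in $s\Delta'$, with $\int U=1$. Then
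$$
\cF(U)\ge h+\frac{2\lambda}{h}\,s^{-2}-Cs^{-5/2}.
$$
Moreover, if $s_j\to\infty$ and such functions $U_j$ satisfy $s_j^2(\cF(U_j)-h)\to2\lambda/h$, then the measures $s_j^{r-1}U_j(s_jy)\,dy$ converge weakly to $\varphi^2dy$.
\end{lem}

\begin{proof}
Let $b=s^{-1/4}$, let $\eta$ be the probability density on $\fa'$ proportional to $e^{-b|y|}$, and put $W:=\eta*U$ and $w:=\sqrt W$. Then $|\nabla W|\le bW$, and $\cF(W)\le\cF(U)$ by convexity. Apply the inequality $\sqrt{h^2+x}\ge h+\frac x{2h}-\frac{x^2}{8h^3}$ with $x=|\nabla W|^2/W^2=4|\nabla w|^2/w^2\le b^2$. This gives
\begin{equation}\label{eq:dir}
\cF(U)\ge h+\frac2h\,\big(1-Cs^{-1/2}\big)\int|\nabla w|^2 .
\end{equation}
Let $D$ be the $\sqrt s$-neighbourhood of $s\Delta'$ and $\chi:=(1-\dist(\cdot,D))_+$. Then $\chi$ is supported in $s'\Delta'$, where $s'=s+C\sqrt s$. Outside $D$ we have $|\nabla(\chi w)|\le2w$, and
$$
\int_{\fa'\setminus D}W\le\int_{|y|\ge\sqrt s}\eta\le Cs^{r}e^{-s^{1/4}}\le Cs^{-4}.
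$$
Therefore
\begin{equation}\label{eq:cut}
\int|\nabla w|^2+Cs^{-4}\ge\int|\nabla(\chi w)|^2\ge\frac{\lambda}{s'^2}\int(\chi w)^2\ge\frac\lambda{s'^2}\,(1-Cs^{-4}).
\end{equation}
Together with \eqref{eq:dir}, this proves the inequality.

In the second assertion, rescale $\chi_jw_j$ from $s_j'\Delta'$ to $\Delta'$, preserving the $L^2$ norm. By \eqref{eq:dir} and \eqref{eq:cut}, the resulting non-negative functions in $H^1_0(\Delta')$ have norms tending to $1$ and Dirichlet integrals tending to $\lambda$. As $\lambda$ is simple, they converge to $\varphi$ in $L^2$. So the rescaled densities $W_j$ converge to $\varphi^2$ in $L^1$. The kernel $\eta$ has width $s^{1/4}=o(s)$, and hence the rescaled $U_j$ converge weakly to the same limit.
\end{proof}

\subsection{Confinement to simplices}

For a non-empty finite set $\cC\subset\Lambda$, let $H_\cC$ be a point of $\cC$ at which $\rho$ is largest, chosen by a fixed ordering of $\Lambda$. Define the \emph{apex} $m_\cC\in\Lambda$ and the \emph{size} $\sigma_\cC$ by
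$$
\alpha_i(m_\cC):=\min_{\cC}\alpha_i\quad(1\le i\le r),\qquad \sigma_\cC:=2\rho(H_\cC-m_\cC).
$$
Then $\cC\subset S(m_\cC,\sigma_\cC)$.

\begin{pro}\label{pro:conf}
Let $\Omega\subset X$ be a bounded open set with smooth boundary, with $V(\Omega)=v=e^T$ and $\P(\Omega)\le2hv$. If $T$ is large enough, there are finite sets $Z(n)\subset\Lambda$, depending in a Borel way on $n\in N$ and partitioned into \emph{clusters}, with the following properties.
\begin{enumerate}[\rm(i)]
\item $\int_N\mu\big(\Omega_n\setminus(Z(n)+Q)\big)\,dn\le CT^{-4}v$.
\item $\mu(\Omega_n\cap(H+Q))\ge cT^{-4r}e^{2\rho(H)}$ for every $H\in Z(n)$.
\item Points in different clusters of $Z(n)$ are at distance greater than $4\gamma T$.
\item Every cluster $\cC$ of $Z(n)$ satisfies
$$
V\Big(\Omega\cap\big(nB_{m_\cC}\times(H_\cC+Q)\big)\Big)\ge T^{-C}e^{\sigma_\cC}.
$$
In particular $\sigma_\cC\le T+C\log T$.
\end{enumerate}
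\end{pro}

\begin{proof}
Put $\eps:=T^{-4r}$, $\delta:=\eps\,T^{-r^2-4}$ and $R:=4\gamma T$. For $H\in\Lambda$, let $F_H(n)\in[0,1]$ be the fraction of the Lebesgue measure of $H+Q$ which belongs to $\Omega_n$. Let
$$
a_H:=V\big(\Omega\cap(N\times(H+Q))\big)+\P\big(\Omega;N\times(H+Q)\big),\qquad\text{so that}\quad\sum_{H\in\Lambda}a_H\le Cv.
$$
For a unit vector $Y\in\fg_{\alpha_i}$ and $\tau\in\R$ we have
\begin{equation}\label{eq:F}
\begin{split}
\int_NF_H\,dn&\le Ce^{-2\rho(H)}a_H,\\
\int_N|F_H(n\exp\tau Y)-F_H(n)|\,dn&\le C|\tau|\,e^{\alpha_i(H)}e^{-2\rho(H)}a_H .
\end{split}
\end{equation}
The first inequality is clear. For the second, the flow of $Y$ preserves the volume and the slab $N\times(H+Q)$, on which $Y$ has length at most $Ce^{\alpha_i(H)}$. So the points of the slab whose orbit meets $\partial\Omega$ within time $|\tau|$ have volume at most $C|\tau|e^{\alpha_i(H)}a_H$.

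\medskip
\emph{STEP 1: almost empty cells.} Call $H$ \emph{occupied} at $n$ if $F_H(n)\ge\eps$. If $H$ is not occupied, the relative isoperimetric inequality in the $r$-dimensional cell gives
$F_H(n)\le C\eps^{1/r}|D\one_{\Omega_n}|(H+Q)$.
Multiply by $e^{2\rho(H)}$, integrate in $n$ and sum over $H$. By \eqref{eq:slice}, the part of $\Omega$ in unoccupied cells has volume at most $C\eps^{1/r}v=CT^{-4}v$.

\medskip
\emph{STEP 2: pruning.} Call $\bH=(H_0,\dots,H_r)\in\Lambda^{r+1}$ \emph{admissible} if its entries are at mutual distance at most $R$; repetitions are allowed. Fix such a tuple. Define $m\in\Lambda$ by $\alpha_i(m)=\alpha_i(H_i)$ for $1\le i\le r$. Let $E=E(\bH)$ be the Borel set of those $n$ at which all entries of $\bH$ are occupied.

For $1\le k\le d$, write $N=\Sigma_k\cdot\exp(\R Y_k)$ with a smooth section $\Sigma_k$, so that $dn$ becomes a product measure. Cut each line $\varsigma\exp(\R Y_k)$, $\varsigma\in\Sigma_k$, at the parameters $\ell_k\Z$, where
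$$
\ell_k:=\delta\,e^{-\alpha_{i(k)}(m)}.
$$
This partitions $N$ into \emph{$k$-segments} of length $\ell_k$. We claim that there is a Borel set $E'=E'(\bH)\subset E$ such that
\begin{equation}\label{eq:dense}
\text{every $k$-segment which meets $E'$ does so in length at least $\delta\ell_k$}
\end{equation}
for all $k$, and
\begin{equation}\label{eq:loss}
|E\setminus E'|\le C\,\frac\delta\eps\sum_{i=1}^re^{-2\rho(H_i)}a_{H_i}.
\end{equation}

Fix $k$, and write $i=i(k)$ and $F=F_{H_i}$. Let $\bar F$ be the average of $F$ over $k$-segments. By \eqref{eq:F} and the choice of $\ell_k$,
$$
\int_N|F-\bar F|\,dn\le\frac1{\ell_k}\int_{-\ell_k}^{\ell_k}\int_N|F(n\exp\tau Y_k)-F(n)|\,dn\,d\tau\le C\delta\,e^{-2\rho(H_i)}a_{H_i}.
$$
Call a $k$-segment \emph{light} if $\bar F<\eps/2$ on it, and \emph{heavy} otherwise. Since $F\ge\eps$ on $E$, the part of $E$ in light $k$-segments has measure at most $C(\delta/\eps)e^{-2\rho(H_i)}a_{H_i}$. By \eqref{eq:F}, the union of the heavy $k$-segments has measure at most $C\eps^{-1}e^{-2\rho(H_i)}a_{H_i}$.

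Remove from $E$ all light $k$-segments, for every $k$. Then let $k$ run cyclically through $1,\dots,d$ infinitely many times. At each stage remove all $k$-segments which meet the current set in length less than $\delta\ell_k$. Let $E'$ be the intersection of this decreasing sequence of Borel sets.

A $k$-segment which meets $E'$ is never removed, so \eqref{eq:dense} follows by passing to the limit. A heavy $k$-segment causes a loss at most once, because it is empty afterwards, and that loss is less than $\delta\ell_k$. So the stages of type $k$ remove in total at most $\delta$ times the measure of the union of the heavy $k$-segments. This proves \eqref{eq:loss}.

\medskip
\emph{STEP 3: the pruned set is large near each of its points.} Let $n\in E'$. Let $S$ be the set of $t\in[-\delta,\delta]^d$ such that
$$
n\,e^{-m}\exp(t_1Y_1)\cdots\exp(t_kY_k)\,e^m\in E'\qquad\text{for }k=1,\dots,d.
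$$
Note that $e^{-m}\exp(t_kY_k)e^m=\exp(t_k\ell_k\delta^{-1}Y_k)$. Hence \eqref{eq:dense} shows that, once $t_1,\dots,t_{k-1}$ have been chosen, the allowed values of $t_k$ have measure at least $\delta^2$. Thus $\mathcal L^d(S)\ge\delta^{2d}$, and Lemma \ref{lem:prod} gives
$$
|E'\cap nB_m|\ge e^{-2\rho(m)}|\Phi(S)|\ge c\,\delta^{2dq}e^{-2\rho(m)}.
$$
The entry $H_0$ is occupied at every point of $E'$. Therefore
\begin{equation}\label{eq:vol}
V\Big(\Omega\cap\big(nB_m\times(H_0+Q)\big)\Big)\ge c\,\eps\,\delta^{2dq}e^{2\rho(H_0-m)}\ge T^{-C}e^{2\rho(H_0-m)}\qquad\text{for all }n\in E'(\bH).
\end{equation}

\medskip
\emph{STEP 4: definition of $Z(n)$.} Start from the finite set of points occupied at $n$. For every admissible $\bH$ with $n\in E(\bH)\setminus E'(\bH)$, delete the entries of $\bH$ at which $\rho$ is smallest. Let $Z(n)$ be what remains. Then (ii) holds.

By \eqref{eq:loss}, the cells deleted because of a given $\bH$, over all $n$, have total volume at most
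$$
Ce^{\min_j2\rho(H_j)}\,|E\setminus E'|\le C\,\frac\delta\eps\sum_{i=1}^ra_{H_i}.
$$
A point of $\Lambda$ occurs in at most $CT^{r^2}$ admissible tuples. So the total deleted volume is at most $C(\delta/\eps)T^{r^2}v=CT^{-4}v$. With Step 1, this proves (i).

\medskip
\emph{STEP 5: the clusters.} Let $\cC\subset Z(n)$ be non-empty, with diameter at most $R$. Take $H_0=H_\cC$, and for $i\geq1$ let $H_i\in\cC$ minimize $\alpha_i$. This tuple is admissible, $m=m_\cC$, and $n\in E(\bH)$. None of its entries was deleted, so $n\in E'(\bH)$. Thus \eqref{eq:vol} gives the inequality in (iv) for $\cC$. Its left side is at most $e^T$, so $\sigma_\cC\le T+C\log T\le2T$. As $\cC\subset S(m_\cC,\sigma_\cC)$, the diameter of $\cC$ is in fact at most $2\gamma T=R/2$.

Applied to pairs of points, this shows that $|H-H'|\le R$ is an equivalence relation on $Z(n)$. Its classes are the clusters, and they satisfy (iii) and (iv).
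\end{proof}

\section{The isoperimetric profile and the regions of large volume}\label{Sec:Proofs}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{STEP 1: the upper bound.} For large $\tau$, put
$$
t_0:=\frac\tau h+\frac{4\log\tau}{\min_i\alpha_i(\xi)},\qquad w(y):=1+\tau^4\varphi(y/\tau)^2,
$$
$$
D_\tau:=\big\{y+t\xi:\ y\in\tau\Delta',\ 1<e^{h(t-t_0)}<w(y)\big\}.
$$
Every positive root is at least $4\log\tau$ on $D_\tau$. Consider the $K$-invariant set $\Omega_\tau:=K\exp(D_\tau)o$. In polar coordinates, up to a common constant factor, its volume and perimeter are those of $D_\tau$ for the density
$$
\prod_{\alpha>0}(2\sinh\alpha)^{\dim\fg_\alpha}=e^{2\rho}\,\big(1+O(\tau^{-4})\big).
$$
We have $\mu(D_\tau)=h^{-1}e^{ht_0}\tau^{r+3}$. Since $\varphi$ vanishes on $\partial\Delta'$, the boundary of $D_\tau$ consists of a flat bottom and a graph. Using $|\nabla w|^2/w\le4\tau^2|\nabla\varphi|^2(y/\tau)$, we bound its area for the density $e^{2\rho}$ by
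$$
e^{ht_0}\int_{\tau\Delta'}\Big(1+\sqrt{w^2+h^{-2}|\nabla w|^2}\Big)dy
\le e^{ht_0}\tau^{r-1}\Big(C+\tau^4+\frac{2\lambda}{h^2}\tau^2\Big).
$$
Therefore
$$
\frac{\P(\Omega_\tau)}{V(\Omega_\tau)}\le h+\frac{2\lambda}{h}\tau^{-2}+C\tau^{-4},\qquad \log V(\Omega_\tau)=\tau+O(\log\tau).
$$
The volume of $\Omega_\tau$ is continuous in $\tau$, so it takes all large values. This gives the upper bound in \eqref{eq:main}.

\medskip
\emph{STEP 2: the lower bound.} By approximation it suffices to consider a bounded open set $\Omega$ with smooth boundary and large volume $v=e^T$. We may assume $\P(\Omega)\le2hv$, and we apply Proposition \ref{pro:conf}. For a cluster $\cC$ of $Z(n)$ put
$$
f_\cC:=\big(1-\dist(\cdot,\cC+Q)\big)_+\one_{\Omega_n},\qquad
U_\cC(y):=\int_\R f_\cC(y+t\xi)\,e^{ht}dt,\qquad M_\cC:=\int U_\cC=\int f_\cC\,d\mu .
$$
By (iii), the cutoff functions of different clusters have disjoint supports. Their gradients have length at most $1$ and vanish almost everywhere on $Z(n)+Q$. Hence, for almost every $n$, \eqref{eq:fibre} gives
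$$
\sum_\cC\cF(U_\cC)\le\int_\fa e^{2\rho}\,d|D\one_{\Omega_n}|+\mu\big(\Omega_n\setminus(Z(n)+Q)\big).
$$
Integrating in $n$ and using \eqref{eq:slice} and (i), we obtain
\begin{equation}\label{eq:sum}
\int_N\sum_\cC\cF(U_\cC)\,dn\le\P(\Omega)+CT^{-4}v,\qquad
(1-CT^{-4})\,v\le\int_N\sum_\cC M_\cC\,dn\le v.
\end{equation}
The support of $f_\cC$ lies in a solid simplex of size $\sigma_\cC+C$ whose apex differs from $m_\cC$ by a bounded multiple of $\xi$. By \eqref{eq:proj},
\begin{equation}\label{eq:supp}
\operatorname{spt}U_\cC\subset\pi(m_\cC)+(\sigma_\cC+C)\Delta'.
\end{equation}
By (iv), Lemma \ref{lem:flat} applies to a translate of $U_\cC/M_\cC$ with $s=T+C\log T$. It yields
\begin{equation}\label{eq:each}
\cF(U_\cC)\ge\Big(h+\frac{2\lambda}{h}T^{-2}-CT^{-5/2}\Big)M_\cC .
\end{equation}
The lower bound in \eqref{eq:main} follows from \eqref{eq:sum} and \eqref{eq:each}.

\medskip
\emph{STEP 3: the mean curvature.} Let $\Omega$ be an isoperimetric region of volume $v=e^T$ and mean curvature $\mathsf H$. Decompose its unit normal as $\nu=\nu_\fa+\sum_\alpha\nu_\alpha$ in the frame of Section \ref{Sec:NP}. Let $\Omega^s$ be the image of $\Omega$ under $(n,H)\mapsto(n,H+s\xi)$. Then
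$$
V(\Omega^s)=e^{hs}v,\qquad
\P(\Omega^s)=e^{hs}\int_{\partial^*\Omega}\Big(|\nu_\fa|^2+\sum_\alpha e^{-2s\alpha(\xi)}|\nu_\alpha|^2\Big)^{1/2}.
$$
Differentiating at $s=0$ gives
$$
\mathsf H=\frac{I_X(v)}{v}-\frac1{hv}\int_{\partial^*\Omega}\sum_\alpha\alpha(\xi)\,|\nu_\alpha|^2 .
$$
On the other hand, $\P(\Omega^1)\ge I_X(e^hv)$ and $\alpha(\xi)>0$ for every positive root. Together with \eqref{eq:main}, this gives
$$
c\int_{\partial^*\Omega}\sum_\alpha|\nu_\alpha|^2\le I_X(v)-e^{-h}I_X(e^hv)=O(vT^{-5/2}).
$$
The expansion of $\mathsf H$ follows.\hfill$\Box$

\subsection{Finer properties of the almost optimal sets: proof of Theorem \ref{thm:shape}}

We drop the index $j$, and $o(1)$ refers to $j\to\infty$. Replacing $\Omega$ by a set within distance $1$ in $L^1$ and in perimeter affects neither the hypothesis nor the conclusion. So we may assume that $\Omega$ is bounded with smooth boundary. We keep the notation of Step 2 above.

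\medskip
\emph{STEP 1: most clusters are almost optimal.} Let $\omega$ be the probability measure on pairs $(n,\cC)$ proportional to $M_\cC\,dn$, and put
$$
x(n,\cC):=T^2\Big(\frac{\cF(U_\cC)}{M_\cC}-h\Big)-\frac{2\lambda}h .
$$
By \eqref{eq:each}, $x\ge-CT^{-1/2}$. By \eqref{eq:sum}, the hypothesis and Theorem \ref{thm:main}, $\int x\,d\omega\le o(1)$. So there is $\eta=o(1)$ with $\omega(\{x>\eta\})=o(1)$. Call a pair \emph{good} if $x\le\eta$. The estimates below are uniform over good pairs.

By \eqref{eq:supp}, Lemma \ref{lem:flat} applies with $s=\max(\sigma_\cC,T/2)+C$. For a good pair it forces $s\ge(1-o(1))T$. Together with (iv), this gives
\begin{equation}\label{eq:size}
\sigma_\cC=(1+o(1))\,T .
\end{equation}
The second part of the lemma then shows that, under the probability measure $M_\cC^{-1}f_\cC\,d\mu$, the law of $\pi(H-m_\cC)/T$ tends to $\varphi^2dy$ on $\Delta'$.

The support of $f_\cC$ has Lebesgue measure at most $CT^r$, and $2\rho\le2\rho(H_\cC)+C$ on it. The part of it where $2\rho<2\rho(H_\cC)-\sqrt T$ has $\mu$-measure at most $CT^re^{2\rho(H_\cC)-\sqrt T}$, which is $o(M_\cC)$ by (ii). Hence, by \eqref{eq:size}, $2\rho(H-m_\cC)/T\to1$ in probability. So the law of $(H-m_\cC)/T$ tends to the measure with density $\varphi^2$ on $\Delta$.

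Let $\Omega'$ be the set of points $p=(n,H)\in\Omega$ with $H\in\cC+Q$ for some good pair $(n,\cC)$. For these points put $\tilde c(p):=ne^{-m_\cC}o$. Then $\kappa(p,\tilde c(p))=H-m_\cC$ by \eqref{eq:kappa}. By (i), $V(\Omega\setminus\Omega')=o(v)$, and replacing each $f_\cC$ by the indicator function of $\Omega_n\cap(\cC+Q)$ changes the total mass by $o(v)$. Thus the limit in Theorem \ref{thm:shape} holds with $\tilde c$ in place of $c_j$.

\medskip
\emph{STEP 2: few centres are needed.} For $H_0,m\in\Lambda$, let $\mathcal N(H_0,m)$ be the set of $n$ for which there is a good pair $(n,\cC)$ with $H_\cC=H_0$ and $m_\cC=m$. Choose a maximal subset of $\mathcal N(H_0,m)$ for which the sets $nB_m$ are pairwise disjoint.

To each chosen triple $(n,H_0,m)$ attach the region $nB_m\times(H_0+Q)$. By (iv) and \eqref{eq:size}, it contains a volume at least $v^{1-o(1)}$ of $\Omega$. A point of $X$ lies in at most $CT^r$ of these regions. Indeed the point determines $H_0$, we have $|m-H_0|\le CT$, and the regions with given $H_0$ and $m$ are disjoint. So at most $v^{o(1)}$ triples are chosen.

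By maximality, each $n\in\mathcal N(H_0,m)$ satisfies $nB_m\cap n'B_m\neq\emptyset$ for some chosen triple $(n',H_0,m)$. Then $e^mn'^{-1}ne^{-m}$ lies in the fixed compact set $BB^{-1}$, and so
$$
\dist(ne^{-m}o,\,n'e^{-m}o)\le C.
$$
Hence $\tilde c$ is within distance $C$ of a Borel map $c:\Omega'\to X$ with at most $v^{o(1)}$ values. Extend $c$ by a constant to $\Omega\setminus\Omega'$. Since $\kappa$ is $1$-Lipschitz and $T\to\infty$, replacing $\tilde c$ by $c$ does not change the limit.\hfill$\Box$

\section{Examples and open problems}\label{Sec:Examples}

\subsection{Explicit constants}

Write \eqref{eq:main} as
$$
I_X(v)=hv\Big(1+\frac{\beta_X+o(1)}{(\log v)^2}\Big),\qquad\beta_X:=\frac{2\lambda}{h^2}.
$$
The number $\beta_X$ is scale invariant. In rank two, $\Delta$ is a segment of length $(\tan\theta_1+\tan\theta_2)/h$, where $\theta_1,\theta_2$ are the angles between $\xi$ and the two walls. Thus $\beta_X=2\pi^2(\tan\theta_1+\tan\theta_2)^{-2}$. For the product of three copies of a rank one space $M$, the simplex is an equilateral triangle of side $\sqrt6/h$. We obtain the following values.
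\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{l|c}
$X$ & $\beta_X$\\ \hline
$M\times M$ & $\pi^2/2$\\
$SL(3,\R)/SO(3)$, $SL(3,\mathbb C)/SU(3)$, $SU^*(6)/Sp(3)$, $E_{6(-26)}/F_4$ & $3\pi^2/2$\\
$SO_0(2,q)/(SO(2)\times SO(q))$, $q\ge3$ & $2\pi^2q^2(q-1)^2/(q^2-2q+2)^2$\\
$M\times M\times M$ & $16\pi^2/9$
\end{tabular}
\end{center}
In rank two, the limit density in Theorem \ref{thm:shape} is $2\sin^2(\pi u)\,du$, where $u\in[0,1]$ is an affine parameter on $\Delta$.

\subsection{Other homogeneous spaces}

The lower bound did not use the group $K$. It used only the frame of Section \ref{Sec:NP}, the facts (a) and (b), and the linear independence of $\alpha_1,\dots,\alpha_r$. For the upper bound one can replace $\Omega_\tau$ by $W\times D_\tau$, where $W\subset N$ is a fixed bounded smooth domain. The lateral boundary $\partial W\times D_\tau$ has area at most $C\tau^{-4}\mu(D_\tau)$, because $e^{-\alpha}\le\tau^{-4}$ on $D_\tau$. So Theorem \ref{thm:main} holds for every solvable group $NA$ with these properties and $\dim A\geq 2$. Products of two or more Damek--Ricci spaces are examples.

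\medskip
\noindent{\bf Open Problem 1}: Show that for exact isoperimetric regions the map $c_j$ in Theorem \ref{thm:shape} can be taken constant. Splitting a region into two equal parts changes the main terms of \eqref{eq:main} by an amount of order $v/(\log v)^3$, which is below our error term.

\medskip
\noindent{\bf Open Problem 2}: Is every isoperimetric region in $X$, or at least every large one, invariant under a maximal compact subgroup of $G$? This would be the higher rank form of the theorem of \cite{Ka}. Theorem \ref{thm:main} and its proof show that the invariant and the unrestricted problems have the same first two terms.

\end{document}
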